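\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,url}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\diag}{diag}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\R{\mathcal R}

\begin{document}

\title[Tame isomonodromic solutions and their relations]{Tame isomonodromic solutions on curves\\ and their algebraic relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Diarra and Loray classified the complete isomonodromic deformations of rank $2$ logarithmic connections obtained from ramified covers. We remove the assumption that a cover is present. In every genus and for all exponents, a solution with Zariski dense monodromy is either algebraic or as transcendental as possible over any given differential field, except in two of their families. We also determine which of these solutions are algebraically dependent, Picard's equation aside. Two maps that do not come from covers appear in the answer.
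\end{abstract}
\maketitle

\section*{Introduction}

Fix a smooth projective complex curve of genus $g$ with $n$ marked points, and suppose that $N=3g-3+n$ is positive. A rank $2$ logarithmic connection with poles at these points follows any deformation of the marked curve, if we ask its monodromy to stay constant. These isomonodromic deformations are the leaves of an algebraic foliation. Once the determinant and the exponents are fixed, they solve a differential system of order $2N$ over the moduli space $M_{g,n}$. For $g=0$ this is a Garnier system, and for $(g,n)=(0,4)$ it is the Painlev\'e VI equation.

A solution may be tame in several ways. It may be algebraic; those with Zariski dense monodromy are classified in \cite{LT,LLL,BM,BGMW}. It may have reducible monodromy, and then it is governed by linear equations (see \cite{Maz}). It may also be the pull-back of a solution of another such system by a family of ramified covers. The main theorem of Diarra and Loray \cite{DL} lists the cases where such a pull-back is a complete deformation. It leaves open whether other mechanisms can lower the transcendence of a solution, or relate two systems.

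For Painlev\'e VI, the transcendence of a single solution over an arbitrary differential field was determined by Watanabe \cite{Wat}; see also Cantat and Loray \cite{CL}. Algebraic relations between several Painlev\'e transcendents are studied in \cite{NP,FN}, mostly for generic exponents, and their complete classification is asked for in \cite{FN}. For $N\ge2$, the closest work is that of Golsefidy and Tamam \cite{GT,GT2}. They describe the closures of infinite mapping class group orbits in $\SL_2$-character varieties, and find exceptional invariant subvarieties for the twice-punctured torus and in genus $2$. This does not determine the transcendence of solutions. Indeed, the Riemann--Hilbert map is transcendental, and a relation with coefficients in a general differential field need not be invariant under the mapping class group.

In this paper we answer both questions for Zariski dense monodromy, with no restriction on $g$ or $n$. The only exponents left out are those of Picard's equation, and only in the second question.

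\section{Known constructions}\label{SecKnown}

\subsection{}\label{SecSetup}
Let $S$ be a smooth irreducible variety carrying a family of marked curves, and let $\nabla$ be an isomonodromic deformation over a ball $U\subset S$. As in \cite{DL}, apparent singular points are deleted, so that $n$ counts the poles with non-scalar monodromy. We call $\nabla$ {\bf complete} if $S\to M_{g,n}$ is dominant. We freely shrink $S$ and $U$, and replace $S$ by finite covers.

We use the traces $k_i=2\cos\pi\theta_i$ in place of the exponents $\theta_i$. Let $\R=\R_{g,n}(k_1,\dots,k_n)$ be the space of conjugacy classes of irreducible $\SL_2(\C)$-representations with non-scalar local monodromies of traces $k_i$. If $n=0$, one apparent point $p_0$ with monodromy $-I$ may survive, so there are two spaces $\R^\pm_{g,0}$. Let $\M\to S$, with the same decorations, be the corresponding moduli space of connections, with fixed determinant and fixed non-resonant residues.

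The space $\M$ is quasi-projective and the isomonodromy foliation is algebraic. The Riemann--Hilbert map identifies each fibre $\M_t$ analytically with $\R$ (see \cite{Sim,Ina}). The group $\pi_1(S)$ acts on $\R$ by mapping classes, through a subgroup of finite index in the complete case. On $\R^-_{g,0}$, mapping classes and traces are only defined up to characters with values in $\pm1$. This will be harmless: we pass to powers of mapping classes, and we keep subsurfaces away from $p_0$.

\subsection{}\label{SecDominant}
Double covers give the following {\bf dominant pull-backs}, which are generically finite and preserve the foliations \cite[Sections 1 and 2.3]{DL}:
\begin{align*}
\M_{0,4}(0,0,k,k')&\to\M_{0,4}(k,k,k',k'), &
\M_{0,4}(0,0,0,k)&\to\M_{1,1}(2-k^2),\\
\M_{0,5}(0,0,0,0,k)&\to\M_{1,2}(k,k), &
\M_{0,6}(0,\dots,0)&\to\M^+_{2,0}.
\end{align*}
The first one is the quadratic transformation. In the second one, $k\ne0$.

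\subsection{}\label{SecRuled}
One can also use a double cover with one branch point at which the connection is regular \cite[Sections 2.1 and 2.2]{DL}. This sends solutions in $\M_{0,4}(0,0,0,k)$ to solutions in $\M_{1,2}(k,-k)$, and solutions in $\M_{0,5}(0,\dots,0)$ to solutions in $\M^-_{2,0}$. A solution or a representation that is projectively of this form is called {\bf ruled}. Ruled representations form a subvariety of dimension $2N-2$.

\subsection{}\label{SecOkamoto}
On a four-holed sphere, write $M_1M_2M_3M_4=I$ and $k_i=\tr M_i$. The traces $x=\tr M_1M_2$, $y=\tr M_2M_3$ and $z=\tr M_1M_3$ satisfy
\begin{equation}\label{EqCubic}
x^2+y^2+z^2+xyz=P_xx+P_yy+P_zz+P_0,
\end{equation}
where
$$P_x=k_1k_2+k_3k_4,\qquad P_y=k_1k_4+k_2k_3,\qquad P_z=k_1k_3+k_2k_4,$$
and $P_0=4-\sum k_i^2-k_1k_2k_3k_4$. These seven traces determine the character. If two quadruples $(k_i)$ give the same coefficients, the two Painlev\'e VI equations are related by an {\bf Okamoto symmetry}, which preserves the time and $(x,y,z)$ (see \cite{IIS,CL}). An equation is of {\bf Picard type} if $(g,n)=(0,4)$ and $(P_x,P_y,P_z,P_0)=(0,0,0,4)$. Only finitely many quadruples give these values.

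\section{Results}

\subsection{}
We first add two maps to the list above. In both, a hyperelliptic curve is replaced by its set of branch points, but the connections are not related by pull-back. They are constructed in section \ref{SecConvolution}.

\begin{prop}\label{PropConv}
There are dominant and generically finite rational maps
$$\M_{1,2}(k,-k)\dashrightarrow\M_{0,5}(2,2,2,2,k^2-2),\qquad
\M^-_{2,0}\dashrightarrow\M_{0,6}(2,2,2,2,2,-2)$$
that preserve the isomonodromy foliations.
\end{prop}

\subsection{Classification of tame solutions}
By a \emph{differential field} we mean a field $K$ of meromorphic functions on $U$ that contains $\C(S)$ and is stable under the rational vector fields of $S$. We write $K(\nabla)$ for the field generated over $K$ by the coordinates of the section $\nabla:U\to\M$.

\begin{thm}\label{ThmA}
Let $\nabla$ be a complete isomonodromic deformation with Zariski dense monodromy, and let $K$ be any differential field.
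\begin{itemize}
\item If $\nabla$ is not ruled, then $\trdeg_KK(\nabla)$ is $0$ or $2N$.
\item If $\nabla$ is ruled, then $\trdeg_KK(\nabla)$ is $0$ or $2N-2$.
\end{itemize}
\end{thm}

With $K=\C(S)$, this says that a leaf with Zariski dense monodromy is algebraic, ruled, or Zariski dense in $\M$. With general $K$, it confirms the expectation, recalled in \cite{DL}, that transcendence grows with $N$.

\begin{cor}
Suppose that $\nabla$ as above is neither algebraic nor ruled. Let $\C(S)=K_0\subset\dots\subset K_m$ be differential fields, each of transcendence degree less than $2N$ over the previous one. Then $\nabla$ is not algebraic over $K_m$.
\end{cor}

\begin{proof}
Otherwise, let $K_i$ be the first field over which it is algebraic. Its transcendence degree over $K_{i-1}$ is positive and less than $2N$, against Theorem \ref{ThmA}.
\end{proof}

\subsection{Classification of relations}
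Two deformations over $U$ are {\bf equivalent} if they are linked by a finite chain of the following moves, used in either direction:
\begin{itemize}
\item an isomorphism of the families of marked curves under which the projective monodromies are conjugate (this includes gauge transformations and twists by rank $1$ connections);
\item an Okamoto symmetry;
\item one of the pull-backs of sections \ref{SecDominant} and \ref{SecRuled};
\item one of the two maps of Proposition \ref{PropConv}.
\end{itemize}
Equivalent deformations generate fields with the same algebraic closure.

\begin{thm}\label{ThmB}
Let $\nabla_0,\dots,\nabla_r$ be complete isomonodromic deformations over the same ball $U\subset S$, on families of curves that may be unrelated and of different types. Assume that each one has Zariski dense monodromy, is not algebraic, and is not of Picard type. Then the fields $\C(S)(\nabla_i)$ are algebraically independent over $\C(S)$ if and only if no two of the $\nabla_i$ are equivalent.
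\end{thm}

The situation of \cite{DL} is the one where $r=1$ and $\nabla_1$ is a pull-back of $\nabla_0$; after enlarging $S$, we may suppose $\nabla_0$ complete. Theorem \ref{ThmB} treats any algebraic dependence, between any number of solutions. It classifies solutions, and we do not derive again the list of the covers themselves.

The last move cannot be omitted, since a Zariski dense leaf of $\M^-_{2,0}$ admits no other move that changes the genus. Picard type has to be excluded, because the group law of the elliptic curve then relates three solutions at a time.

\section{Twist flows and differential fields}

\subsection{}
Let $\Sigma$ be the punctured surface. From now on, a \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves on $\Sigma$, and $i(a,b)$ is the geometric intersection number. Two curves are \emph{dual} if they meet once. They are \emph{neighbours} if they are dual, or if they meet twice and fill a four-holed sphere. We write $f_c=2\cosh\ell_c$ for the trace along $c$, and $\tau_c$ for the Dehn twist.

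The space $\R$ is smooth, symplectic and irreducible of dimension $2N$ (see \cite{Go88,Sim,Wh}). The $f_c$ generate the coordinate ring of the relative character variety \cite{GX}, so their Hamiltonian fields $H_c$ span every tangent space of $\R$.

Where $f_c\ne\pm2$, Goldman \cite{Go86} describes the orbits of $H_c$ as follows. Put the monodromy of $c$ in the form $\diag(e^{\ell_c},e^{-\ell_c})$, cut along $c$, and glue again with $u=\diag(e^\zeta,e^{-\zeta})$. We call this \emph{twisting} along $c$, and we set $\xi_c=\partial/\partial\zeta$. The Dehn twist corresponds to $\zeta=\ell_c$.

If $b$ is dual to $c$, and its monodromy has diagonal entries $p,q$, twisting along $c$ gives
\begin{equation}\label{EqDual}
f_b=pe^\zeta+qe^{-\zeta}.
\end{equation}
In the notation of section \ref{SecOkamoto}, twisting along the curve of trace $x$ gives
\begin{equation}\label{EqTwist}
y=y_0+y_+e^{2\zeta}+y_-e^{-2\zeta},\qquad y_0=\frac{2P_y-xP_z}{4-x^2},
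\end{equation}
with $y_+=(M_2)_{12}(M_3)_{21}$ and $y_-=(M_2)_{21}(M_3)_{12}$. Goldman's formula for the Poisson bracket shows that $\{y,z\}$ is a non-zero constant multiple of $2x+yz-P_x$.

\subsection{}
Let $\nabla$ and $K$ be as in Theorem \ref{ThmA}, and put $\delta=\trdeg_KK(\nabla)$. Embed $\M$ in $S\times\mathbb P^m$.

\begin{lemma}\label{LemBounded}
There are a point $t_0\in U$, an integer $d$, and an irreducible closed algebraic subvariety $W\subset\M_{t_0}$ of dimension $\delta$ containing $\nabla(t_0)$, such that $\gamma W$ is algebraic of degree at most $d$ for every $\gamma\in\pi_1(S,t_0)$.
\end{lemma}

\begin{proof}
Work in an affine chart of $\M$ that meets the leaf. The polynomials over $K$ vanishing on $\nabla$ form a prime ideal of dimension $\delta$, stable under derivation along the foliation. Choose generators, and write their derivatives as combinations of the generators. This involves finitely many elements of $K$, which we may suppose holomorphic on $U$. The common zero set $Z$ of the generators is then a union of pieces of leaves. Its fibres $Z_t$ are algebraic of degree at most some $d$. After shrinking $U$, they have pure dimension $\delta$.

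Fix $t_0$, and let $W$ be the closure in $\M_{t_0}$ of a component of $Z_{t_0}$ through $\nabla(t_0)$. For $t$ in the universal cover $\tilde S$, let $W_t$ be the transport of $W$ along the leaves. It is closed, analytic and irreducible. Let $h_t(j)$ be the dimension of the space of forms of degree $j$ restricted to $W_t$.

For $t$ near $t_0$, the set $W_t$ lies in the closure of a component of $Z_t$. Chardin's bound \cite{Cha} for the Hilbert function of an irreducible variety of dimension $\delta$ and degree at most $d$ gives
$$h_t(j)\le d\binom{j+\delta}{\delta}.$$
This inequality says that certain minors vanish, in the matrices obtained by evaluating monomials at transported points of $W$. These minors are locally holomorphic in $t$, so the inequality holds on all of $\tilde S$. Thus the Zariski closure of $W_t$ is irreducible, of dimension $\delta$ and of degree at most $d$. It must coincide with $W_t$ in $\M_t$.
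\end{proof}

We now view $W$ as an analytic subset of $\R$. A curve $c$ is {\bf active} if $f_c$ is non-constant on $W$, and {\bf frozen} otherwise. Passing from Dehn twists to twist flows is a familiar step in the study of orbit closures \cite{GX,CL,GT}, and has an analogue for translation surfaces \cite{Wr}. The point here is that $W$ is not assumed invariant under any mapping class.

\begin{prop}\label{PropTangent}
If $a$ is active, then $H_a$ is tangent to $W$.
\end{prop}

\begin{proof}
By Picard's theorem, a non-constant holomorphic function on an irreducible quasi-projective variety omits only finitely many values. This applies to $f_a$ on $W$, and on its smooth part.

Take a large integer $Q$ such that $\tau_a^{2Q}$ comes from $\pi_1(S)$. This map fixes every point where $f_a=2\cos(\pi j/Q)$ with $0<j<Q$. Hence $W\cap\tau_a^{2Q}W$ contains $Q-O(1)$ disjoint non-empty hypersurfaces of $W$. If the two varieties were distinct, B\'ezout's theorem would bound the number of components of their intersection by $d^2$. Therefore $\tau_a^{2Q}W=W$.

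At a point where $\ell_a/\pi i$ is real and irrational, the orbit under $\tau_a^{2Q}$ is dense in the circle $\zeta\in i\mathbb R$ of the twist orbit. So $H_a$ is tangent to $W$ at such smooth points. Since $f_a$ has countably many critical values, there is a smooth point of $W$ where $f_a\in(-2,2)$ and $df_a\ne0$. Near it, tangency holds on a dense subset of the real hypersurface $\{f_a\in\mathbb R\}$. It follows that it holds identically.
\end{proof}

\section{Classification of invariant subvarieties}

A representation is \emph{dihedral} if it normalises a maximal torus. For subvarieties of the character variety that are invariant under the mapping class group, the next statement belongs to the results of \cite{GT,GT2}. We need it without that invariance, and give an independent proof.

\begin{prop}\label{PropLocal}
Let $W\subset\R$ be an irreducible closed analytic subset of positive dimension that contains a non-dihedral representation. Assume that $H_a$ is tangent to $W$ for every active curve $a$. Then either $W=\R$, or $W$ has dimension $2N-2$ and consists of ruled representations.
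\end{prop}

Theorem \ref{ThmA} follows from Lemma \ref{LemBounded} and Propositions \ref{PropTangent} and \ref{PropLocal}, since a ruled solution obviously has $\delta\le2N-2$.

In the proof, $\rho$ is a very general point of $W$. It is not dihedral. Any commutation relation or trace identity between words that holds at $\rho$ holds on all of $W$. In particular, it survives twisting along active curves. We write $T$ for the diagonal torus.

\subsection{Genus $0$}
Write the monodromy as $M_1\cdots M_n=I$. For $i<j$, the product $M_iM_j$ is the monodromy of a curve $a_{ij}$ surrounding an arc between two punctures. The traces of the $M_i$ and $M_iM_j$ determine the character up to finitely many choices, so some $a_{ij}$ is active. For an active $a_{ij}$, the pair $M_i,M_j$ is irreducible, as otherwise $\tr M_iM_j$ could take only two values.

{\bf We claim} that if two arcs have exactly one endpoint in common and are otherwise disjoint, and one gives an active curve, then so does the other. Suppose not. After changing generators, $a_{12}$ is active and $a_{23}$ is frozen. Put $A=M_1M_2=\diag(\lambda,\lambda^{-1})$, where $\lambda$ varies on $W$. Both off-diagonal entries of $M_2$ are non-zero, so $M_3$ is diagonal by (\ref{EqTwist}). It is constant and non-scalar.

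Since $\tr M_2$ and $\tr M_2M_3$ are constant, so are the diagonal entries $p,q$ of $M_2$. But $k_1=\lambda q+\lambda^{-1}p$ is constant too. Hence $p=q=0$, and $M_1,M_2$ are antidiagonal.

Let $M_j$ be non-diagonal, with $j\ge4$. By a braid we may suppose $j=4$. If the curve with monodromy $M_3M_4$ were active, twisting along it would conjugate $M_3$ by the centraliser of $M_3M_4$, leaving $A$ unchanged. As $M_3$ must still commute with $A$, that torus would normalise $T$, hence be equal to $T$, and $M_4$ would be diagonal. So $\tr M_3M_4$ is constant.

Moving the third puncture to the front gives the generators $M_3,M_1,M_2,M_4,\dots$. The same argument, with $A$ and $M_3$ exchanged, shows that $\tr AM_4$ is constant. As for $M_2$, it follows that $M_4$ is antidiagonal. Thus every $M_j$ normalises $T$, a contradiction. The claim is proved, and {\it all the $a_{ij}$ are active.}

Let $v_i$ be the trace-free part of $M_i$. The traces along the $a_{ij}$ give the Gram matrix of the $v_i$. If the $v_i$ span $\mathfrak{sl}_2$, an infinitesimal deformation preserving this matrix is an infinitesimal conjugation. Then the $H_{a_{ij}}$ span $T_\rho\R$, and $W=\R$.

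Otherwise, all $v_i$ lie in a plane $\Pi$, spanned by $v_1,v_2$ and also by $v_3,v_4$. Make $M_1M_2$ diagonal and twist along $a_{12}$. We see that $\Pi$ is invariant under $T$. By irreducibility it is not a Borel subalgebra, so it is the space of antidiagonal matrices. As $M_1M_2$ is diagonal, $k_1v_2+k_2v_1=0$, so $k_1=k_2=0$. By cyclic symmetry all $k_i$ vanish. Then every $M_i=v_i$ is antidiagonal, a contradiction.

\subsection{Positive genus}
For a separating curve $c$, call \emph{inside} a side of $c$ whose complement has positive genus. Glue along $c$ a pair of pants of the inside, and a pair of pants of the outside whose other boundary curves are non-separating. We get a four-holed sphere in which $c$ has trace $x$. The curves of traces $y$ and $z$ are non-separating, as their homology classes show. Each boundary curve is peripheral, non-separating, or separating with a smaller inside.

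{\bf Assume} that all non-separating curves are frozen. Some separating curve $c$ is active, and we take one with minimal inside. The four boundary traces are then constant, so both pairs of pants are irreducible. By (\ref{EqTwist}), twisting along $c$ changes $y$, a contradiction.

{\bf Assume} that all non-separating curves are active. The functions whose Hamiltonian fields are tangent to $W$ form a Poisson algebra. By the formula for $\{y,z\}$ and induction on the inside, this algebra contains $f_c$ for every separating $c$. Hence $W=\R$.

Any two non-separating curves are joined by a chain of dual curves (see \cite[Chapter 4]{FM}). So it remains to treat the case of an active curve $a$ with a frozen dual curve $b$. We shall often use the following consequence of (\ref{EqDual}).
\begin{itemize}
\item[$(*)$] A curve dual to an active curve is frozen if and only if its monodromy is antidiagonal, in a basis where that of the active curve is diagonal.
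\end{itemize}

\subsection{A frozen dual curve}
Let $A=\diag(\lambda,\lambda^{-1})$ and $B$ be the monodromies of $a$ and $b$, so that $B$ is antidiagonal. Cutting along $a\cup b$ gives a surface $C$ bounded by a square. We put the base point at its lower left corner, with $a$ horizontal. The boundary loop $\partial$ has monodromy $ABA^{-1}B^{-1}=A^2$.

A based simple loop in $C$ is \emph{positive} if its outgoing end is the one nearer to the lower side, as for $\partial$. Put $L(M)=\tr(A^{-1}M)$.

\begin{lemma}\label{LemL}
The monodromy $M$ of a positive loop $\mu$ is diagonal or satisfies $L(M)=0$.
\end{lemma}

\begin{proof}
The loop $\mu^{-1}a$ is an arc from the left side of the square to the right side. It defines a curve $a'$ disjoint from $a$ and dual to $b$, with monodromy $A'=M^{-1}A$. Suppose that $A'$ is not diagonal.

If $a'$ were active, $(*)$ would show that $B$ conjugates $A'$ to its inverse. Twisting along $a$, the same would hold for $uB$ for all $u\in T$, and $T$ would centralise $A'$. So $a'$ is frozen. The curve $b'=\tau_{a'}^{\pm1}b$ with monodromy $A'B$ is dual to both $a$ and $a'$. As $A'B$ is not antidiagonal, $b'$ is active by $(*)$. Applying $(*)$ to $b'$ and $a'$ gives $\tr A'=0$, that is $L(M)=0$.
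\end{proof}

Two positive loops form a \emph{pair} $(\mu_1,\mu_2)$ if they meet only at the base point, where both ends of $\mu_1$ come before those of $\mu_2$. Then $\mu_1\mu_2$ is positive, and $(\mu_1\mu_2\mu_1^{-1},\mu_1)$ and $(\mu_2,\mu_2^{-1}\mu_1\mu_2)$ are pairs.

\begin{lemma}\label{LemPair}
Let $M_1,M_2$ be the monodromies of a pair. If $M_1$ does not normalise $T$ and $M_2\ne\pm I$, then $M_1M_2=\pm A^2$.
\end{lemma}

\begin{proof}
Let $p,q$ be the diagonal entries of $M_1$. They are not both zero, and $L(M_1)=0$ reads $p=-\lambda^2q$. If $M_2$ were diagonal, we would also have $L(M_1M_2)=0$, which forces $p=q=0$. So $M_2$ is not diagonal. For the same reason $M_1M_2M_1^{-1}$ is not diagonal, and $L$ vanishes on both.

Suppose that $M_1M_2$ is not diagonal, so that $L(M_1M_2)=0$. Apply $L$ to the identity
$$M_1M_2M_1^{-1}=\tr(M_1)M_1M_2-\tr(M_1M_2)M_1-M_2+\tr(M_2)I.$$
We get $\tr M_2=0$. Together with $L(M_2)=0$, this makes $M_2$ antidiagonal. Then $M_2^{-1}M_1M_2$ is non-diagonal with diagonal entries $q,p$. Lemma \ref{LemL} gives $q=-\lambda^2p$, hence $p=q=0$, a contradiction.

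So $M_1M_2=\diag(\nu,\nu^{-1})$, and $M_2$ has diagonal entries $q\nu$ and $p/\nu$. Now $L(M_2)=0$ gives $\nu^2=\lambda^4$.
\end{proof}

Since $\rho$ is not dihedral, some standard generator $\mu$ of $\pi_1(C)$ has a monodromy $M$ that does not normalise $T$. We may take $\mu$ positive. It surrounds one puncture or is non-separating. Cut $C$ along $\mu$, and let $C'$ be the piece bounded by $\mu'=\mu^{-1}\partial$. In the non-separating case, $C'$ has one more boundary component, which we count as a puncture. All punctures of $C'$ have non-scalar monodromy.

The monodromy $M'=M^{-1}A^2$ of $\mu'$ does not normalise $T$, and $L(M')=0$. Hence $\tr M'\ne0$, and $M'$ has order greater than $2$ in $\PSL_2(\C)$. By Lemma \ref{LemPair}, each positive loop of $C'$ is sent to $1$ or $M'$ in $\PSL_2(\C)$. So the projective representation of $C'$ is abelian, and each puncture is sent to $M'$.

There is at least one puncture in $C'$, since $M'\ne1$. There are not two, since $M'^2\notin\{1,M'\}$. Suppose that $C'$ has a handle, and let $h$ be the homology class of a non-separating curve. Both $h$ and $-h$ are represented by positive loops, so $h$ is sent to $1$. The same applies to the sum of $h$ and the class of the puncture, which is absurd. Thus $C'$ is a once-punctured disc, and {\it $(g,n)$ is $(1,2)$ or $(2,0)$.}

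\subsection{The two ruled families}
The surface is now hyperelliptic. We may suppose that $a$ and $b$ lie over arcs $w_1w_2$ and $w_2w_0$ between branch points. Join $w_0$ to each other branch point $w_i$ by disjoint arcs, chosen so that the curves above them are $b$, $\tau_a^{\pm1}b$, and curves $a'\ne a$ disjoint from $a$ and dual to $b$. The first two have trace zero.

Each $a'$ is of the form $\mu^{-1}a$, where $\mu$ is positive and surrounds one puncture (if $g=1$) or is non-separating (if $g=2$). Suppose that its monodromy $M$ is diagonal. Then so is $M'=M^{-1}A^2$. If $g=1$, the representation is dihedral. If $g=2$, then $M'=\pm EM^{-1}E^{-1}$, where $E$ is the monodromy of the other generator of $C$. As $A^2$ is non-scalar, so is $M$. Hence $E$ normalises $T$, and $\rho$ is dihedral again. So $M$ is not diagonal, and $a'$ has trace zero by Lemma \ref{LemL}.

Let $\sigma_i$ be the generators of order $2$ of the orbifold group of the quotient, attached to these arcs. The elements $\sigma_i\sigma_0$, $i\ne0$, generate $\pi_1(\Sigma)$, and we have just seen that they are sent to involutions of $\PSL_2(\C)$. We can therefore extend the projective representation by
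$$\sigma_0\mapsto1,\qquad\sigma_i\mapsto\rho(\sigma_i\sigma_0).$$
For $g=1$ there is no further relation to check. For $g=2$ the relation is
$$1=\sigma_1\cdots\sigma_5\sigma_0=(\sigma_1\sigma_0)(\sigma_2\sigma_0)^{-1}(\sigma_3\sigma_0)(\sigma_4\sigma_0)^{-1}(\sigma_5\sigma_0),$$
and it is respected. Thus $W$ consists of ruled representations.

It remains to show that $\dim W\ge2N-2$. The field $H_a$ is non-zero on $W$, because $a$ has an active dual curve $b'$. It annihilates the non-constant function $f_a$. So $\dim W\ge2$, which settles $g=1$.

For $g=2$, the one-holed torus $C$ has non-constant boundary trace, so it contains an active curve $c$. Let $c'\subset C$ be dual to $c$. If $c'$ were frozen, $(*)$ would show that $\rho|_C$ normalises a torus containing $A^2$, and $\rho$ would be dihedral. So $c'$ is active, and $\{f_c,f_{c'}\}\ne0$ by (\ref{EqDual}). The fields $H_a,H_c,H_{c'}$ are then independent, and all annihilate $f_a$. Hence $\dim W\ge4$, and Proposition \ref{PropLocal} is proved.

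\section{Classification of relations}

We prove Theorem \ref{ThmB}. Only one implication needs an argument.

\subsection{General points}\label{SecGeneral}
Gluing irreducible representations of pairs of pants shows two things. The traces along a pants decomposition are independent functions on $\R$, and a general point of $\R$ is irreducible on any given pair of pants.

At a general point, twisting along $a$ turns $f_b$ into a Laurent polynomial in $e^\zeta$ whose extreme exponents are exactly $\pm i(a,b)$. Indeed, each extreme coefficient is a product of matrix entries, one for each arc of $b\setminus a$. If an entry vanished, the pair of pants determined by that arc would be reducible. In particular, distinct curves have generically independent differentials $df_c$.

Let $a$ be a neighbour of $b$, and let $F(\zeta)$ be $f_b$ along a general twist orbit of $a$. It has the form (\ref{EqDual}) or (\ref{EqTwist}). For each $\epsilon=\pm1$, the zeros of $F-2\epsilon$ are all simple or all double. In case (\ref{EqDual}) they are simple, since $pq\ne1$. In case (\ref{EqTwist}), take the discriminant in $z$ of (\ref{EqCubic}) at $y=2\epsilon$. The zeros are double if and only if, identically on $\R$,
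\begin{equation}\label{EqDouble}
P_x=\epsilon P_z\qquad\text{and}\qquad P_z^2+4(2\epsilon P_y+P_0-4)=0.
\end{equation}
If this holds for both signs, the coefficients are $(0,0,0,4)$. The boundary traces are then constant, so $\R$ is of Picard type. Thus, outside Picard type, {\it at least one sign gives simple zeros.} We call $b$ {\bf primitive} if both signs do, for some neighbour $a$.

\begin{lemma}\label{LemBranch}
Suppose that $F-2\epsilon$ has simple zeros, and write locally $F=2\cosh\ell$. Let $\alpha\ne0$ and $\beta$ be constants such that $\cosh(\alpha\ell+\beta)$ extends to an entire function of $\zeta$. Then $\alpha\ell^*+\beta\in\pi i\Z$ whenever $\cosh\ell^*=\epsilon$.
\end{lemma}

\begin{proof}
The map $F:\C\to\C$ is a ramified covering with two critical values. By lifting a path, we can continue $\ell$ to a zero of $F-2\epsilon$ at which it takes the value $\ell^*$. Turning around that zero changes $\ell-\ell^*$ into its opposite. So $\cosh(\alpha\ell^*+\beta+h)$ is an even function of $h$.
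\end{proof}

\subsection{Normal forms}\label{SecNormal}
We may replace each $\nabla_i$ by an equivalent solution. First replace ruled solutions by the genus $0$ solutions they come from. These are not of Picard type, as their monodromy is Zariski dense. By Theorem \ref{ThmA}, each leaf is now Zariski dense, and its transcendence degree over any differential field is zero or maximal. Both properties are preserved by the dominant maps of section \ref{SecDominant} and Proposition \ref{PropConv}, which apply to dense leaves in both directions.

Using these maps, we arrange that {\it none of the spaces is $\R_{1,1}$, $\R^\pm_{2,0}$, $\R_{1,2}(k,\pm k)$ or $\R_{0,5}(0,\dots,0)$.} For the last one, pass through $\R_{1,2}(0,0)$ to $\R_{0,5}(2,2,2,2,-2)$.

On the remaining spaces $\R_{1,2}(k_1,k_2)$, {\it every curve is primitive.} This is clear for non-separating curves. For a separating curve of trace $y$, cut along a disjoint non-separating curve of trace $f$. Then $P_x=P_z=(k_1+k_2)f$ and $P_y=k_1k_2+f^2$. Condition (\ref{EqDouble}) gives $k_1+k_2=0$ for $\epsilon=-1$, and $(k_1-k_2)^2(f^2-4)=0$ for $\epsilon=1$.

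We also arrange that {\it every curve is primitive in type $(0,4)$.} If (\ref{EqDouble}) holds, a change of signs makes $\epsilon=1$. Choose $k,k'$ with $2kk'=P_x$ and $k^2+k'^2=P_y$. The coefficients are then those of the traces $(k',k,k,k')$. After an Okamoto symmetry, we can undo a quadratic transformation and reach the traces $(0,0,k,k')$. These are not of Picard type, and two of their coefficients $P_x,P_y,P_z$ vanish. If some curve is still not primitive, repeat the operation. This time the two equal coefficients are zero, so we reach traces $(0,0,0,k)$ with $k\ne0$, for which (\ref{EqDouble}) fails.

\subsection{Matching the twists}
Suppose that the family $\nabla_0,\dots,\nabla_r$ is dependent, and minimal with this property. Then $r\ge1$, and by the dichotomy above each $\nabla_i$ is algebraic over the others.

Consider the Zariski closure of the joint leaf in the fibre product of the moduli spaces. After a finite cover of $S$, its general fibre $V\subset\R_0\times\dots\times\R_r$ is irreducible. It is invariant under $\pi_1(S)$. Each projection of $V$ forgetting one factor is dominant and generically finite, for the algebraic structures of the moduli spaces of connections. At a general point, $TV$ is therefore the graph of a map $\sum_{j\ge1}\phi_j$, where each $\phi_j:T\R_j\to T\R_0$ is an isomorphism.

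\begin{lemma}\label{LemMatch}
For every curve $c_0$ on $\Sigma_0$ there are curves $c_j$ on $\Sigma_j$, constants $\alpha_j\ne0$ and $\beta$, and integers $m_0,\dots,m_r>0$ with the following properties. Some element of $\pi_1(S)$ acts on each $\Sigma_j$ as $\tau_{c_j}^{m_j}$. Near a general point of $V$, for suitable branches,
$$\ell_{c_0}=\sum_{j\ge1}\alpha_j\ell_{c_j}+\beta,$$
and each field $m_0\alpha_j\xi_{c_0}+m_j\xi_{c_j}$, $j\ge1$, is tangent to $V$.
\end{lemma}

\begin{proof}
The image of $\pi_1(S)$ in the mapping class group of $\Sigma_0$ defines a finite cover of its moduli space, dominated by $S$. Take a punctured algebraic curve germ in $S$ tending to a general point of the boundary divisor of that cover on which $c_0$ is pinched. By stable reduction, a suitable power and conjugate $\gamma$ of the loop around the puncture acts on $\Sigma_0$ as $\tau_{c_0}^{m_0}$ with $m_0>0$. It acts on each other $\Sigma_j$ as a product, possibly empty, of positive powers of disjoint twists.

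Let $\ell=(\ell_1,\dots,\ell_s)$ collect the functions $\ell_c$ for all curves in these products. They are independent functions on $Y=\R_1\times\dots\times\R_r$. The real locus $\{\ell\in(i\mathbb R)^s\}$ has points at which $d\ell$ has rank $s$. Near such a point, it is contained in no proper complex analytic subset. So we may work near a point of this locus over which $V\to Y$ is an unramified cover, of degree $d$ say. We choose a sheet consisting of general points of $V$, and we regard $\ell_{c_0}$ as a function on $Y$ through this sheet.

If $\ell\in\frac{\pi i}{q}\Z^s$, then $\gamma^{2q}$ fixes the point of $Y$, so $\gamma^{2q\,d!}$ fixes the points of $V$ above it. At a general point of $\R_0$, twisting along $c_0$ has stabiliser contained in $\{\pm I\}$, by (\ref{EqDual}) or (\ref{EqTwist}). Therefore
$$\ell\in\frac{\pi i}{q}\Z^s\quad\Longrightarrow\quad\ell_{c_0}\in\frac{\pi i}{eq}\Z,\qquad\text{where }e=2m_0\,d!.$$
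So $\ell_{c_0}$ is locally constant on a dense set of real levels of $\ell$, and is a function of $\ell$ alone. Its second differences on the lattice $\frac{\pi i}{q}\Z^s$ are $O(q^{-2})$ and belong to $\frac{\pi i}{eq}\Z$. They vanish for large $q$. Hence $\ell_{c_0}$ is an affine function of $\ell$.

At the lattice points above, a suitable power $\gamma^Q$ has differential $1+Q\Theta_j$ on $T\R_j$. Here $\Theta_j=\sum m_c\,\xi_c\otimes d\ell_c$, summed over the twists $\tau_c^{m_c}$ occurring on $\Sigma_j$. This differential preserves $TV$, so $\Theta_0\phi_j=\phi_j\Theta_j$ at these points, and hence identically. The rank of $\Theta_j$ is the number of curves occurring, and $\Theta_0$ has rank one. So exactly one curve $c_j$ occurs on $\Sigma_j$. The same identity gives $\alpha_j\ne0$ and $\phi_j(m_j\xi_{c_j})=m_0\alpha_j\xi_{c_0}$. Analytic continuation on $V$ finishes the proof.
\end{proof}

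The integral curves of these fields are defined for all complex times, and they stay in the closed analytic set $V$.

Let $a_0,b_0$ be neighbours on $\Sigma_0$. Follow the field given by the lemma for $a_0$ and $j=1$; it does not move the factors $j\ge2$. Write the relation for $b_0$ as $\ell_{b_1}=\alpha\ell_{b_0}+\beta$, where $\beta$ now includes the terms $j\ge2$. Then $\beta$ is constant on each orbit, and $f_{b_1}$ is entire on it. By Lemma \ref{LemBranch}, $\beta$ takes its values in a countable set. If $r\ge2$, however, $\beta$ is a non-constant holomorphic function on $V$. {\it Therefore $r=1$.}

\subsection{Matching the surfaces}
We now write $\Sigma,\Sigma'$ for the two surfaces, which have the same $N$, and we use primes for the second factor. Each curve $c$ on $\Sigma$ has a partner $c'$ on $\Sigma'$ with
$$\ell'_{c'}=\alpha_c\ell_c+\beta_c.$$
The partner is characterised by the proportionality of $df_c$ and $df'_{c'}$ on $V$. By symmetry, $c\mapsto c'$ is a bijection, and it commutes with $\pi_1(S)$.

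Lemma \ref{LemBranch} gives $2\alpha_c\in\Z$, and $\alpha_c\in\Z$ if $c$ is primitive. The same holds for $1/\alpha_c$ and $c'$. Choosing branches with $\alpha_c>0$, we get $\alpha_c\in\{\frac12,1,2\}$. If $\alpha_c$ is an integer, the lemma also gives $\beta_c\in\pi i\Z$. Thus
\begin{equation}\label{EqAlpha}
\alpha_c=1\ \Rightarrow\ f'_{c'}=\pm f_c,\qquad\qquad\alpha_c=2\ \Rightarrow\ f'_{c'}=\pm(f_c^2-2).
\end{equation}

The flow on $V$ attached to a curve $a$ twists along $a$ by $\zeta$ and along $a'$ by $\eta_a\zeta$, for some $\eta_a>0$. Comparing the growth of $\ell_b$ and $\ell'_{b'}$ as $\zeta\to+\infty$, section \ref{SecGeneral} gives $\eta_a\,i(a',b')=\alpha_b\,i(a,b)$. Exchanging $a$ and $b$ shows that $\alpha_a\eta_a=\alpha_b\eta_b$ when they intersect. So this product is a constant $\kappa$, and
\begin{equation}\label{EqInter}
\kappa\,i(a',b')=\alpha_a\alpha_b\,i(a,b)\qquad\text{for all }a,b.
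\end{equation}

\begin{lemma}\label{LemHomeo}
All $\alpha_c$ are equal to $1$, and $c\mapsto c'$ is induced by a homeomorphism $\Sigma\to\Sigma'$.
\end{lemma}

\begin{proof}
If $N=1$, both surfaces are four-punctured spheres and all curves are primitive, so $\alpha_c=1$. By (\ref{EqInter}) the bijection preserves the pairs with minimal intersection. It is an automorphism of the Farey graph, and so comes from a homeomorphism.

Let $N\ge2$. By (\ref{EqInter}) the bijection preserves disjointness. We use the theorem of Ivanov, Korkmaz and Luo, in the form given in \cite{Luo}. Such a bijection is induced by a homeomorphism, once surfaces of type $(1,2)$ or $(2,0)$ are replaced by their hyperelliptic quotients. Between two surfaces of type $(1,2)$, it is induced by a homeomorphism if it preserves separating curves.

Put $e_c=2$ for a separating curve in type $(1,2)$, and $e_c=1$ in all other cases. In type $(1,2)$, the intersection number on the quotient sphere is $2i(a,b)/e_ae_b$. So (\ref{EqInter}) shows that $\alpha_ce_c/e_{c'}$ {\it is constant.}

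We also need the following remark. Let $a,b$ be neighbours in a four-holed sphere, with $a',b'$ also neighbours, and suppose $\alpha_b=2$. By (\ref{EqAlpha}), the square of (\ref{EqTwist}) contains only two non-constant exponentials. Hence $y_0=0$ identically, that is $P_y=P_z=0$.

{\bf Neither surface has type $(1,2)$.} The bijection comes from a homeomorphism, and $\alpha_c$ is constant. If it is not $1$, we may suppose by symmetry that it is $2$. By the remark, $P_x=P_y=P_z=0$ on every four-holed sphere of $\Sigma$. Such a sphere has a non-peripheral boundary curve. If this curve occurs twice in the boundary, one of the three coefficients is non-constant. So it occurs once, and varying its trace shows that the other three boundary traces are identically zero. Thus every four-holed sphere is bounded by three punctures of trace zero. This forces $\R=\R_{0,5}(0,\dots,0)$, which has been excluded.

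{\bf Both have type $(1,2)$.} All curves are primitive, so $\alpha_c=1$ and $e_c/e_{c'}$ is constant. Hence separating curves are preserved.

{\bf Only $\Sigma$ has type $(1,2)$.} Each $\alpha_c$ is an integer and $\alpha_ce_c$ is constant, so $\alpha_b=2$ for non-separating $b$. Apply the remark with a separating neighbour $a$. We get $k_1+k_2=0$, which has been excluded.
\end{proof}

This homeomorphism conjugates the two actions of $\pi_1(S)$ on curves. The mapping classes fixing all curves form a finite group. After a finite cover of $S$, it therefore conjugates the two monodromy homomorphisms. It preserves orientation, since the exponents $m_j$ in Lemma \ref{LemMatch} are positive.

The rigidity theorem of Imayoshi and Shiga \cite{IS} states that a non-isotrivial family of marked curves over a quasi-projective curve is determined by its monodromy. Applied to general curves in $S$, it shows that {\it the two families of marked curves are isomorphic.} We identify them. We then have $f'_c=\epsilon_cf_c$ on $V$ for every curve $c$, with $\epsilon_c=\pm1$.

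\subsection{Matching the representations}
Let $(\rho,\rho')$ be a general point of $V$. On any four-holed sphere, the second root $\tilde z=P_z-xy-z$ of (\ref{EqCubic}) is also the trace of a curve. Therefore
$$\epsilon_zz+\epsilon_{\tilde z}(P_z-xy-z)=P'_z-\epsilon_x\epsilon_yxy.$$
Along the flow attached to the curve of trace $x$, the functions $x,P_z,P'_z$ are constant, while $(y,z)$ describes a non-degenerate conic. Comparing coefficients, and using symmetry, we get
\begin{equation}\label{EqSigns}
\epsilon_x\epsilon_y\epsilon_z=1,\qquad P'_x=\epsilon_xP_x,\qquad P'_y=\epsilon_yP_y,\qquad P'_z=\epsilon_zP_z.
\end{equation}

{\bf Type $(0,4)$.} After multiplying $\rho'$ by a sign character, the two points have the same $(x,y,z)$ and lie on the same cubic. They are related by an Okamoto symmetry.

In the other cases, cut $\Sigma$ along disjoint non-separating curves $a_1,\dots,a_g$, to get a sphere $\Sigma^*$ with $2g+n$ holes. We show that $\rho$ and $\rho'$ are projectively conjugate on $\Sigma^*$.

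{\bf Type $(1,2)$.} With $f=f_{a_1}$, we have $P_x=k_1k_2+f^2$ and $P_y=P_z=(k_1+k_2)f$. As $f$ varies, (\ref{EqSigns}) gives $\epsilon_x=1$ and $k_1'k_2'=k_1k_2$. Using a sign character, we make $f'=f$ and $\epsilon_y=\epsilon_z=1$. Then $\{k_1',k_2'\}=\{k_1,k_2\}$. The hyperelliptic involution is an automorphism of the family that exchanges the punctures and fixes every curve. After applying it if necessary, all seven traces agree.

{\bf The case $2g+n\ge5$.} Each four-holed sphere in $\Sigma^*$ has a boundary curve $c$ that is non-peripheral in $\Sigma^*$, say with trace $k_4$. Vary $k_4$ while fixing the other boundary traces. Then (\ref{EqSigns}) gives
$$k_1'=\epsilon_y\epsilon_ck_1,\qquad k_2'=\epsilon_z\epsilon_ck_2,\qquad k_3'=\epsilon_x\epsilon_ck_3.$$
These three signs define a character whose values on the curves of traces $x,y,z,k_4$ are $\epsilon_x,\epsilon_y,\epsilon_z,\epsilon_c$. So $\rho$ and $\rho'$ are projectively conjugate on this sphere.

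Now cover $\Sigma^*$ by a chain of four-holed spheres, in which consecutive ones share a pair of pants with two boundary curves non-peripheral in $\Sigma^*$. These two traces are general, so the representation of the pair of pants has trivial centraliser in $\PSL_2(\C)$. The conjugations therefore glue.

In both cases, $\rho'$ is projectively obtained from $\rho$ by twisting along each $a_i$, by some $\zeta_i$. Take $b$ dual to $a_i$ and disjoint from the other $a_j$, and write $\ell=\ell_{a_i}$. For the curves $\tau_{a_i}^jb$, formula (\ref{EqDual}) gives
$$pe^{\zeta_i+j\ell}+qe^{-\zeta_i-j\ell}=\pm(pe^{j\ell}+qe^{-j\ell}),\qquad j=0,1,2.$$
Two of the three signs agree, and $p\ne0$, so $e^{\zeta_i}=\pm1$. Thus $\rho$ and $\rho'$ are projectively conjugate.

The relations obtained are closed conditions, so they hold on all of $V$. In particular they hold for the monodromies of $\nabla_0$ and $\nabla_1$, which are therefore equivalent. Theorem \ref{ThmB} is proved.

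\section{From hyperelliptic curves to unipotent local monodromy}\label{SecConvolution}

We prove Proposition \ref{PropConv}. The ingredients are known. The passage from hyperelliptic surfaces to Stokes matrices is the one studied by Fan and Whang \cite{FW}. The passage from reflections to transvections is Katz's middle convolution \cite{Katz}, in the explicit form of Dettweiler and Reiter \cite{DR}.

Write the curve as a double cover of $\mathbb P^1$, with involution $\iota$ and with $m=4$ or $6$ finite branch points. We put over $\infty$ the two punctures if $g=1$, and the points $p_0,\iota(p_0)$ if $g=2$. Let $D_1,D_2$ be the monodromies at these two points. In both cases $D_2$ is conjugate to $-D_1$.

Given a connection $E$, the connection $E\otimes\iota^*E$ descends to a rank $4$ connection on $\mathbb P^1$, whose local monodromies at the branch points are reflections. We apply to it the middle convolution with parameter $-1$. Both operations are algebraic on connections and depend topologically on the monodromy. So they give a rational map that preserves isomonodromy, and it remains to compute the monodromy.

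Let $\sigma_1,\dots,\sigma_m$ be the orbifold generators, and put $e_i=\rho(\sigma_i\sigma_1)$. Endow the space $\mathrm{Mat}_2(\C)$ with the quadratic form $\det$. The rank $4$ monodromy sends $\sigma_i$ to the reflection in $e_i$. The product of these $m$ reflections is conjugate to $X\mapsto D_1XD_2^{-1}$. Its $(-1)$-eigenspace is the space of intertwiners between $-D_2$ and $D_1$. It has dimension $2$ if $g=1$ and $4$ if $g=2$, that is $m-2$ in both cases.

Let $G$ be the upper unitriangular matrix with entries
$$s_{ij}=\tr(e_ie_j^{-1})=\tr\rho(\sigma_i\sigma_j),\qquad i<j.$$
The Gram matrix of the $e_i$ is $G+G^t$. The reflections it defines on $\C^m$ have product $-G^{-1}G^t$. The map $\C^m\to\mathrm{Mat}_2(\C)$ sending the basis vectors to the $e_i$ intertwines the two systems of reflections, which act trivially on its kernel and cokernel. Hence the $(-1)$-eigenspaces correspond, and $G-G^t$ has rank $2$.

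By the formulae of \cite{DR}, the convolution is given by the transvections $M_1,\dots,M_m$ of the skew form $G-G^t$, acting on the plane $\C^m/\ker(G-G^t)$. They are unipotent, their product is induced by $G^{-1}G^t$, and
$$\tr M_iM_j=2-s_{ij}^2.$$
If $g=1$ and $k=\mu+\mu^{-1}$, the matrix $G^{-1}G^t$ has eigenvalues $1,1,\mu^2,\mu^{-2}$, so the monodromy at $\infty$ has trace $k^2-2$. If $g=2$, the product of the $M_i$ is $-I$. The point $\infty$ is then apparent, and we delete it by changing the sign of one $M_i$.

Finally, the $s_{ij}$ give the traces of the generators $e_i$ and of their products two by two. They determine $\rho$ up to finitely many choices, so the map has finite fibres. Its general value is irreducible, since $s_{12}\ne0$. For dimension reasons, this value has non-scalar monodromy at all the remaining poles. The source and target have the same dimension and are irreducible, so the map is dominant.

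\begin{thebibliography}{99}

\bibitem{BGMW} I. Biswas, S. Gupta, M. Mj, J. P. Whang, \emph{Surface group representations in $\SL_2(\C)$ with finite mapping class orbits}, Geom. Topol. 26 (2022).

\bibitem{BM} S. Bronstein, A. Maret, \emph{Tykhyy's conjecture on finite mapping class group orbits}, arXiv:2409.04379.

\bibitem{CL} S. Cantat, F. Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier 59 (2009).

\bibitem{Cha} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem{DR} M. Dettweiler, S. Reiter, \emph{Middle convolution of Fuchsian systems and the construction of rigid differential systems}, J. Algebra 318 (2007).

\bibitem{DL} K. Diarra, F. Loray, \emph{Ramified covers and tame isomonodromic solutions on curves}, arXiv:1412.8196.

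\bibitem{FW} Y.-W. Fan, J. P. Whang, \emph{Surfaces, braids, Stokes matrices, and points on spheres}, arXiv:2009.07104.

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FN} J. Freitag, J. Nagloo, \emph{Algebraic relations between solutions of Painlev\'e equations}, arXiv:1710.03304.

\bibitem{Go86} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem{Go88} W. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).

\bibitem{GX} W. Goldman, E. Xia, \emph{Ergodicity of mapping class group actions on $\mathrm{SU}(2)$-character varieties}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011.

\bibitem{GT} A. S. Golsefidy, N. Tamam, \emph{Closure of orbits of the pure mapping class group in the character variety}, Proc. Natl. Acad. Sci. USA 122 (2025).

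\bibitem{GT2} A. S. Golsefidy, N. Tamam, \emph{Exceptional orbits of the pure mapping class group in the character variety}, preprint.

\bibitem{IS} Y. Imayoshi, H. Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, in Holomorphic functions and moduli II, Springer, 1988.

\bibitem{Ina} M. Inaba, \emph{Moduli of parabolic connections on a curve and Riemann--Hilbert correspondence}, J. Algebraic Geom. 22 (2013).

\bibitem{IIS} M. Inaba, K. Iwasaki, M.-H. Saito, \emph{B\"acklund transformations of the sixth Painlev\'e equation in terms of Riemann--Hilbert correspondence}, Int. Math. Res. Not. (2004).

\bibitem{Katz} N. Katz, \emph{Rigid local systems}, Princeton University Press, 1996.

\bibitem{LLL} Y. H. J. Lam, A. Landesman, D. Litt, \emph{Finite braid group orbits on $\SL_2$-character varieties}, arXiv:2308.01376.

\bibitem{LT} O. Lisovyy, Y. Tykhyy, \emph{Algebraic solutions of the sixth Painlev\'e equation}, J. Geom. Phys. 85 (2014).

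\bibitem{Luo} F. Luo, \emph{Automorphisms of the complex of curves}, Topology 39 (2000).

\bibitem{Maz} M. Mazzocco, \emph{The geometry of the classical solutions of the Garnier systems}, Int. Math. Res. Not. (2002).

\bibitem{NP} J. Nagloo, A. Pillay, \emph{On algebraic relations between solutions of a generic Painlev\'e equation}, J. Reine Angew. Math. 726 (2017).

\bibitem{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem{Wat} H. Watanabe, \emph{Birational canonical transformations and classical solutions of the sixth Painlev\'e equation}, Ann. Scuola Norm. Sup. Pisa 27 (1998).

\bibitem{Wh} J. P. Whang, \emph{Global geometry on moduli of local systems for surfaces with boundary}, Compos. Math. 156 (2020).

\bibitem{Wr} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).

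\end{thebibliography}

\end{document}
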